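\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Def}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\begin{document}
\title{Almost Einstein metrics on all manifolds of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $M^n$ be a smooth manifold without boundary, $n\ge 3$, and let $Ric_g$ be the Ricci tensor of a metric $g$ on $M$. It is an old question (see \cite{Be}) whether the Einstein equation $Ric_g=-g$ restricts the topology of a closed manifold when $n\ge 5$. The approximate form of this question asks for a complete metric with
\begin{equation}
-\Lambda g\le Ric_g\le -g\quad\mbox{on}~~M,
\label{pinch}
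\end{equation}
where the constant $\Lambda$ is as close to $1$ as possible. We write $\Lambda(n)$ for the infimum of the numbers $\Lambda$ for which (\ref{pinch}) has a complete solution on every $n$-manifold.

Gao and Yau (\cite{GY}) found metrics of negative Ricci curvature on all closed $3$-manifolds. Lohkamp (\cite{Loh}) then proved that for each $n\ge 3$ there are constants $a(n)>b(n)>0$ such that every $n$-manifold has a complete metric with $-a(n)g<Ric_g<-b(n)g$. In other words,
\begin{equation}
\Lambda(n)<\infty\quad\mbox{for all}~~n\ge 3.
\label{lohkamp}
\end{equation}
His proof superposes local deformations along a covering of $M$, and it does not give a bound which is uniform in $n$.

In low dimensions $\Lambda(n)$ stays away from $1$. If $n=3$ and $\Lambda<2$, then (\ref{pinch}) forces negative sectional curvature, so $\Lambda(3)\ge 2$. If $n=4$ and $\Lambda<3$, then (\ref{pinch}) forces $R_g^2>3|Ric_g|^2$, where $R_g$ is the scalar curvature. By the Chern--Gauss--Bonnet formula a closed manifold with such a metric has positive Euler characteristic, so $\Lambda(4)\ge 3$.

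In higher dimensions, solutions of (\ref{pinch}) with $\Lambda$ near $1$ are known on special manifolds. Among them are locally symmetric and K\"ahler--Einstein manifolds, Dehn fillings of hyperbolic manifolds (\cite{An}), and the manifolds of pinched sectional curvature constructed in \cite{GT}, \cite{FJ} and \cite{On}. On a general manifold, conformal deformations can make one symmetric function of the eigenvalues of $Ric_g$ constant, as in the work of Gursky and Viaclovsky (\cite{GV}) and Gursky, Streets and Warren (\cite{GSW}). In this direction Li and Zhu (\cite{LZ}) showed that every compact manifold with boundary has a metric with $Ric_g<0$, $\det(-Ric_g)=1$ and minimal boundary. These results give no universal bound on the ratio of the eigenvalues.

To our knowledge it has remained open whether $\Lambda(n)$ is bounded, and whether some fixed $\Lambda>1$ in (\ref{pinch}) restricts the topology in arbitrarily large dimensions. We answer both questions.

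\begin{theorem}
There is an absolute constant $C>0$ such that every smooth manifold $M^n$ without boundary, $n\ge 3$, compact or not, has a complete smooth metric $g$ with
\[
-\Big(1+\frac{C}{\sqrt n}\Big)g\le Ric_g\le -g\quad\mbox{on}~~M.
\]
In particular $\Lambda(n)$ is bounded, and $\Lambda(n)\to 1$ as $n\to\infty$.
\label{main}
\end{theorem}

Thus, for any $\epsilon>0$, every manifold of dimension at least $\max\{3,C^2\epsilon^{-2}\}$ solves the Einstein equation up to a pointwise relative error $\epsilon$. This includes spheres, exotic spheres and tori.

It is convenient to normalize as in hyperbolic space. For a metric $g$ on an $n$-manifold, put
\[
\E(g):=\sup\big\{|Ric_g(X,X)+(n-1)|~:~|X|_g=1\big\}.
\]
We will deduce Theorem~\ref{main} from the following statement, whose proof does not use (\ref{lohkamp}).

\begin{theorem}
There is an absolute constant $C_0>0$ such that every smooth manifold $M^n$ without boundary, $n\ge 2$, has a complete smooth metric $g$ with $\E(g)\le C_0\sqrt n$.
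\label{defect}
\end{theorem}

The construction also applies to manifolds with boundary. Asymptotically hyperbolic metrics are defined in Section 2.

\begin{theorem}
Let $M^n$, $n\ge 3$, be a compact smooth manifold with $\partial M\neq\emptyset$.

(i) $M$ has a smooth metric $g$ with $\E(g)\le C_0\sqrt n$ and totally geodesic boundary.

(ii) For every metric $h$ on $\partial M$, the interior of $M$ has an asymptotically hyperbolic metric $g$ with conformal infinity $[h]$ and $\E(g)\le C_0\sqrt n$.
\label{boundary}
\end{theorem}

\begin{remark}
We do not decide whether $\Lambda(n)=1$ in any fixed dimension $n\ge 5$, and we do not know whether the rate $n^{-1/2}$ is optimal.
\end{remark}

In \cite{LZ} the metric near a boundary, which need not be umbilic, is written in tubular neighborhood normal coordinates. It is multiplied by a function of the distance to the boundary so that the Ricci curvature becomes negative in a collar, and the rest of the manifold is filled in by Lohkamp's theorem. Our construction also involves deforming a collar and filling in, but both steps must preserve the pinching.

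In the collar we use one factor for each block of tangential directions. If about $n$ of these factors oscillate with amplitude $n^{-1/2}$, their combined effect lowers the Ricci curvature in two or three chosen directions by an amount of order $1$. The other eigenvalues change only by $O(n^{-1/2})$. With this device we stop the exponential growth of a nearly hyperbolic end, two directions at a time, and obtain an almost Einstein cylinder with two concave boundaries. The filling is done by attaching handles, and the core of a handle of index $k$ is supplied by the same construction in dimension $k$.

Several ingredients come from earlier work. The slow change of cross section in Lemma~\ref{funnel} and the warped metric (\ref{extension}) are used for sectional curvature by Farrell and Jones (\cite{FJ}) and Ontaneda (\cite{On}). For handles of index one, the gluing in Lemma~\ref{handle} is the boundary connected sum of Mazzeo and Pacard (\cite{MP}). The oscillating maps in Lemma~\ref{spiral} are built from Nash's spirals (\cite{Na1}). The fact that scalar fields with linear or circular profiles can balance a negative cosmological constant along flat directions is familiar in holography (\cite{AW}, \cite{DG}).

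Section 2 contains the curvature formulas and the normalization of a collar at infinity. Handles are attached in Section 3. Section 4 gives the Ricci estimates for the oscillating factors, and Section 5 constructs the cylinder. Theorem~\ref{defect} is proved in Section 6, and the other two theorems in Section 7.

\section{Tubular Neighborhood Normal Coordinates at Infinity}

Throughout the paper, $C$ and the constants implied by $O(\cdot)$ are absolute. In particular they do not depend on $n$. Symmetric $2$-tensors are measured in the operator norm. We fix a smooth nondecreasing function $\chi:\R\to[0,1]$ with
\[
\chi(t)=0\quad\mbox{for}~~t\le \tfrac14,\qquad \chi(t)+\chi(1-t)=1.
\]

We recall the Ricci tensor of a multiply warped product
\[
G=g_X+\sum_i e^{2w_i}g_i\quad\mbox{on}~~X\times\prod_i F_i,
\]
where $(F_i,g_i)$ has dimension $d_i$ and $w_i$ is a function on $X$ (see \cite[9.106]{Be} for one fiber, from which the general case follows by iteration). The tensor $Ric_G$ is block diagonal, and
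\begin{eqnarray}
Ric_G|_{X}&=&Ric_{g_X}-\sum_i d_i\big(\nabla^2 w_i+dw_i\otimes dw_i\big),\label{ricbase}\\
Ric_G|_{F_i}&=&Ric_{g_i}-\Big(\Delta w_i+\big\langle\nabla w_i,\sum_l d_l\nabla w_l\big\rangle\Big)e^{2w_i}g_i.\label{ricfiber}
\end{eqnarray}
All derivatives here are taken with respect to $g_X$.

Let $W^n$ be a compact manifold and let $\partial_+W$ be a union of components of $\partial W$. Let $x\ge 0$ be a defining function of $\partial_+W$. A metric $g$ on $W\setminus\partial_+W$ is called {\it asymptotically hyperbolic} on $W$ if $\bar g=x^2g$ extends to a smooth metric on $W$ and $|dx|_{\bar g}=1$ on $\partial_+W$. This condition is local along $\partial_+W$ and does not depend on the choice of $x$. The conformal class induced by $\bar g$ on $\partial_+W$ is the {\it conformal infinity} of $g$.

By \cite[Lemma 5.2]{GL}, one can choose $x$ so that $|dx|_{\bar g}=1$ in a neighborhood of $\partial_+W$. Then $x$ is the $\bar g$-distance to $\partial_+W$. In the tubular neighborhood normal coordinates of $\bar g$ we have
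\begin{equation}
g=x^{-2}(dx^2+h_x),
\label{normal}
\end{equation}
where $h_x$ is a family of metrics on $\partial_+W$ which is smooth up to $x=0$.

\begin{lemma}
Let $g$ be asymptotically hyperbolic on $W$ with $\E(g)<\Theta$. Let $h$ be any metric on $\partial_+W$, and let $K\subset W\setminus\partial_+W$ be compact. Then there is an asymptotically hyperbolic metric $\tilde g$ with $\E(\tilde g)<\Theta$, such that $\tilde g=g$ on $K$ and
\[
\tilde g=x^{-2}(dx^2+h)\quad\mbox{for small}~~x.
\]
\label{funnel}
\end{lemma}
{\bf Proof of Lemma~\ref{funnel}.} Put $r=-\log x$ in (\ref{normal}). For large $T$, let $\tilde g=g$ outside $\{r\ge T\}$, and on $\{r\ge T\}$ let
\[
\tilde g=dr^2+e^{2r}k_r,\qquad k_r=\big(1-\chi(\tfrac rT-1)\big)h_{e^{-r}}+\chi(\tfrac rT-1)h.
\]
The metrics $k_r$ lie in a fixed $C^2$-compact set of metrics on $\partial_+W$. As $T\to\infty$, both $\partial_rk_r$ and $\partial_r^2k_r$ tend to $0$ in $C^1$, uniformly for $r\ge T$.

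The level sets of $r$ have shape operator $S=I+\frac12k_r^{-1}\partial_rk_r$. Hence $S\to I$, while $\partial_rS$, the tangential covariant derivative of $S$ and the intrinsic curvature of the level sets tend to $0$. By the Riccati, Gauss and Codazzi equations, the sectional curvatures of $\tilde g$ tend to $-1$ uniformly on $\{r\ge T\}$. So any sufficiently large $T$ will do. $\clubsuit$

\section{Attaching Handles}

Let $\hat W=W\cup(\partial_+W\times[0,1])$ be $W$ with an exterior collar added, and set $\partial_+\hat W=\partial_+W\times\{1\}$.

\begin{Def}
A smooth metric on $W$ is $\Theta$-extendable if it is the restriction of an asymptotically hyperbolic metric $g$ on $\hat W$ with $\E(g)<\Theta$.
\end{Def}

We allow $W$ or $\partial_+W$ to be empty. We call $W'$ an {\it elementary enlargement} of $W$ if it is obtained from $\hat W$ by attaching at most one handle along $\partial_+\hat W$. The part of $\partial W'$ which is not contained in $W$ is denoted by $\partial_+W'$.

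\begin{Def}
A $k$-cap of radius $\rho$ is a smooth metric on the closed ball $B^k$ which equals
\[
dr^2+\rho^2e^{2r}g_{S^{k-1}}
\]
in a collar $[0,\delta)\times S^{k-1}$ of $\partial B^k=\{0\}\times S^{k-1}$. Here $g_{S^{k-1}}$ is the unit round metric.
\end{Def}

Note that $r$ increases towards the interior of the ball, so the boundary of a cap is concave.

Let $(Z^k,g_Z)$ be a Riemannian manifold with $1\le k\le n$. Let $S^{n-k}_+=\{\omega\in S^{n-k}:\omega_0\ge 0\}$ be the unit hemisphere, with round metric $g_+$; it is a point if $k=n$. On the part of $Z\times S^{n-k}_+$ where $\omega_0>0$, consider
\begin{equation}
G_Z=\omega_0^{-2}(g_Z+g_+).
\label{extension}
\end{equation}
Since $|d\omega_0|_{g_+}=1$ on the equator, $G_Z$ satisfies the asymptotically hyperbolic condition along $\{\omega_0=0\}$.

The metric $g_X=\omega_0^{-2}g_+$ is the hyperbolic metric, and $f=1/\omega_0$ is the hyperbolic cosine of the distance from the pole. Thus $\nabla^2f=fg_X$ and $|\nabla f|^2=f^2-1$. We apply (\ref{ricbase}) and (\ref{ricfiber}) to $G_Z=g_X+f^2g_Z$. The block along $X$ is $-(n-1)g_X$, and the block along $Z$ is
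\[
Ric_{g_Z}-\big((n-k)f^2+(k-1)(f^2-1)\big)g_Z.
\]
Hence $Ric_{G_Z}+(n-1)G_Z=Ric_{g_Z}+(k-1)g_Z$. As $f\ge 1$, this gives
\begin{equation}
\E(G_Z)\le\E(g_Z).
\label{extdefect}
\end{equation}

\begin{lemma}
Let $W'$ be an elementary enlargement of $W^n$. If a handle of index $k\ge 1$ is attached, assume that there are $k$-caps with $\E<\Theta$ of every sufficiently large radius. Then every $\Theta$-extendable metric on $W$ extends to a $\Theta$-extendable metric on $W'$ in which all curves from $W$ to $\partial_+W'$ have length at least $1$.
\label{handle}
\end{lemma}
{\bf Proof of Lemma~\ref{handle}.} It is enough to extend the given metric to an asymptotically hyperbolic metric on $W'$ with $\E<\Theta$. Indeed, we can then delete a very thin open collar of $\partial_+W'$, and identify what is left with $W'$ by a diffeomorphism which is the identity near $W$.

If no handle is attached, we use the extension to $\hat W$ given by the hypothesis. If $k=0$, we add a disjoint copy of hyperbolic space.

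Now let $1\le k\le n$. Identify $S^{k-1}\times B^{n-k}$ with its image in $\partial_+\hat W$ under the attaching map, and let $z$ be the coordinate on $B^{n-k}$. Choose a metric $h$ on $\partial_+\hat W$ which equals $g_{S^{k-1}}+|dz|^2$ on this set. By Lemma~\ref{funnel} with $K=W$, we may assume that the metric on $\hat W$ is
\[
x^{-2}\big(dx^2+|dz|^2+g_{S^{k-1}}\big)
\]
where $x^2+|z|^2$ is small. Take $\rho$ large, and write $(x,z)=\rho^{-1}e^{-r}\omega$ with $\omega\in S^{n-k}_+$. Near $r=0$ the metric becomes
\begin{equation}
\omega_0^{-2}\big(dr^2+\rho^2e^{2r}g_{S^{k-1}}+g_+\big).
\label{polar}
\end{equation}

Remove the set $S^{k-1}\times\{x^2+|z|^2<\rho^{-2}\}$ from $\hat W$, and glue in $B^k\times S^{n-k}_+$ along $\{r=0\}=S^{k-1}\times S^{n-k}_+$. The result is $\hat W$ with the given handle attached, that is, $W'$. On the new piece we use the metric (\ref{extension}), where $g_Z$ is a $k$-cap of radius $\rho$ with $\E(g_Z)<\Theta$.

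On both sides of $r=0$ the metric is given by (\ref{polar}). It is therefore smooth and asymptotically hyperbolic on $W'$. By (\ref{extdefect}) it has $\E<\Theta$. $\clubsuit$

\section{Ricci Estimates}

Fix once and for all a closed oriented surface $\Sigma$ with a metric of curvature $-1$. By Nash's theorem (\cite{Na2}), every closed Riemannian manifold has a smooth isometric embedding in a Euclidean space. We fix such embeddings of the three manifolds
\begin{equation}
\Sigma,\qquad \R/\Z,\qquad \R^2/\Z^2
\label{three}
\end{equation}
in one space $\R^{q_0}$, and we put $q=4q_0+2$. All of these choices are independent of $n$.

In the following, primes denote derivatives in $r$. We consider smooth functions $v,a,b$ on a compact interval $I$ of length greater than $2n$, which satisfy
\begin{equation}
\left\{
\begin{array}{l}
v\ge 0,\quad 0\le a\le 1,\quad 0\le b\le 1,\\[2pt]
a=b=0\quad\mbox{within distance $n$ of}~~\partial I,\\[2pt]
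|a'|,~|a''|,~|b'|,~|v''|\le \frac1n,\\[2pt]
|v'|\le 1,\quad a^2(v')^2\le b+\frac1{n^2}.
\end{array}
\right.
\label{slow}
\end{equation}
No upper bound is assumed for $v$ or for the length of $I$.

\begin{lemma}
Let $(F,g_F)$ be one of the manifolds (\ref{three}), let $n\ge 2$, and assume (\ref{slow}). Then there is a smooth map $\phi:I\times F\to\R^q$, vanishing near $\partial I\times F$, such that
\begin{equation}
\sum_{\alpha=1}^q d\phi_\alpha\otimes d\phi_\alpha=\Big(b+O\big(\tfrac1n\big)\Big)dr^2+a^2e^{2v}g_F
\label{pullback}
\end{equation}
and
\begin{equation}
|\phi|+|\phi''|+e^{-2v}|\Delta_F\phi|\le C.
\label{phibound}
\end{equation}
\label{spiral}
\end{lemma}
{\bf Proof of Lemma~\ref{spiral}.} Let $\iota:F\to\R^{q_0}$ be the fixed embedding, and define
\[
P:\R^{q_0}\to\R^{2q_0},\qquad P(y)=(\cos y_1,\sin y_1,\cdots,\cos y_{q_0},\sin y_{q_0}).
\]
The map $P$ is an isometric immersion, and $|P|^2=q_0$. Fix $\zeta\in C_c^\infty((-1,1))$ with
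\begin{equation}
\sum_{l\in\Z}e^{-2(s-l)}\zeta(s-l)^2=1\quad\mbox{for all}~~s\in\R.
\label{partition}
\end{equation}
With an absolute constant $\lambda\ge 1$ to be fixed below, put
\[
\psi_l(r,y)=\lambda^{-1}a(r)\,\zeta\big(v(r)-l\big)\,P\big(\lambda e^l\iota(y)\big),\qquad
\psi=\Big(\sum_{l~{\rm even}}\psi_l,~\sum_{l~{\rm odd}}\psi_l\Big).
\]
Then $\psi$ takes values in $\R^{4q_0}$, and in each of the two sums the terms have disjoint supports. Since $|P|$ is constant, $\psi_l'$ is orthogonal to the derivatives of $\psi_l$ along $F$. Using (\ref{partition}), we find that $\psi$ pulls the Euclidean metric back to
\begin{equation}
\mu\,dr^2+a^2\sum_l\zeta(v-l)^2e^{2l}g_F=\mu\,dr^2+a^2e^{2v}g_F,
\label{psipull}
\end{equation}
where
\[
\mu=|\psi'|^2=\frac{q_0}{\lambda^2}\sum_l\Big(a'\zeta(v-l)+av'\frac{d\zeta}{ds}(v-l)\Big)^2\le\frac{C}{\lambda^2}\big((a')^2+a^2(v')^2\big).
\]
The function $\mu$ depends only on $r$. We fix $\lambda$ so that $C/\lambda^2\le\frac14$ in the last inequality. Then (\ref{slow}) gives
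\begin{equation}
\mu\le\frac14\Big(b+\frac1n\Big).
\label{mubound}
\end{equation}

Again by (\ref{slow}), $|\psi|+|\psi''|\le C$. On the support of $\psi_l$ we have $l\le v+1$. Since $v\ge 0$,
\[
e^{-2v}|\Delta_F\psi_l|\le Ce^{-2v}\big(\lambda e^{2l}+e^l\big)\le C.
\]
So $\psi$ satisfies (\ref{phibound}).

It remains to correct the coefficient of $dr^2$. Let $\beta(r)$ be a primitive of
\[
\beta'=\Big(b+\frac1n-\mu\Big)^{1/2}.
\]
By (\ref{mubound}), $\beta$ is smooth, and $\max\{\mu,\frac{3}{4n}\}\le(\beta')^2\le 2$. Also $|\mu'|\le 2|\psi'||\psi''|\le C\sqrt\mu$. Hence
\[
|\beta''|\le\frac{|b'|+|\mu'|}{2\beta'}\le C.
\]
Let $\eta(r)=\chi\big({\rm dist}(r,\partial I)/n\big)$, and define
\[
\phi=(\psi,~\eta\cos\beta,~\eta\sin\beta).
\]
This map vanishes near $\partial I\times F$. It satisfies (\ref{phibound}), because $|\eta'|+|\eta''|\le C/n$. Its last two components add $\big((\eta')^2+\eta^2(\beta')^2\big)dr^2$ to (\ref{psipull}).

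At distance at least $n$ from $\partial I$ we have $\eta=1$, and the total coefficient of $dr^2$ is $b+\frac1n$. Elsewhere $b=\mu=0$, and the coefficient is $O(\frac1n)$. This proves (\ref{pullback}). $\clubsuit$
\vskip 5pt

Let $n_0=8q+5$, and assume $n\ge n_0$. Write $n-1=d_0+2p$ with $d_0\in\{1,2\}$, so that $p-1\ge 4q$. Let $(F_0,g_0)$ be the flat torus $\R^{d_0}/\Z^{d_0}$, and let $(F_i,g_i)$, $1\le i\le p$, be copies of $\Sigma$. Put
\begin{equation}
N=F_0\times F_1\times\cdots\times F_p,\qquad h_N=g_0+g_1+\cdots+g_p.
\label{N}
\end{equation}
We have $Ric_{g_i}=-c_ig_i$, where $c_0=0$, and $c_i=1$, $d_i=2$ for $i\ge 1$.

Consider on $I\times N$ a metric
\begin{equation}
G=dr^2+\sum_{i=0}^pe^{2u_i(r)}g_i,\qquad\mbox{and put}\quad H=\sum_{i=0}^pd_iu_i'.
\label{background}
\end{equation}
By (\ref{ricbase}) and (\ref{ricfiber}), the eigenvalues of $Ric_G$ along $\partial_r$ and along $F_i$ are
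\begin{equation}
\kappa_r=-H'-\sum_{i}d_i(u_i')^2,\qquad \kappa_i=-c_ie^{-2u_i}-u_i''-Hu_i'.
\label{eigen}
\end{equation}
The next lemma removes an excess of Ricci curvature along $\partial_r$ and along one factor $F_j$.

\begin{lemma}
Let $G$ be as in (\ref{background}) with all $u_i\ge 0$, and let $0\le j\le p$. Assume that the functions $u_i$ with $i<j$ coincide, and that $u_i=0$ for $i>j$. Assume that $v=u_j$ and two functions $a,b$ satisfy (\ref{slow}), that
\begin{equation}
H^2\le n,\qquad H^2b\le 2,
\label{Hbound}
\end{equation}
and that
\begin{equation}
Ric_G+G=b\,dr^2+a^2e^{2v}g_j+O(n^{-1/2}).
\label{excess}
\end{equation}
Then there is a metric $\tilde G$ on $I\times N$, equal to $G$ near $\partial I\times N$, with
\[
Ric_{\tilde G}+\tilde G=O(n^{-1/2}).
\]
\label{correct}
\end{lemma}
{\bf Proof of Lemma~\ref{correct}.} Let $X=I\times F_j$, with the metric $g_X=dr^2+e^{2v}g_j$. Let $\phi:X\to\R^q$ be given by Lemma~\ref{spiral}. From (\ref{pullback}) and (\ref{Hbound}),
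\begin{equation}
|H\phi'|^2=H^2\Big(b+O\big(\tfrac1n\big)\Big)\le C.
\label{drift}
\end{equation}

One of the sets $\{i:1\le i<j\}$ and $\{i:j<i\le p\}$ has at least $(p-1)/2$ elements. Call it $J$. The functions $u_i$ with $i\in J$ are all equal. Choose $2q$ disjoint subsets $J_1^\pm,\cdots,J_q^\pm$ of $J$, each with
\[
\nu=\Big\lfloor\frac{p-1}{4q}\Big\rfloor\ge\frac nC
\]
elements. For $i\ne j$ define a function $\xi_i$ on $X$ by
\[
\xi_i=\pm\frac{\phi_\alpha}{2\sqrt\nu}\quad\mbox{if}~~i\in J_\alpha^\pm,\qquad \xi_i=0\quad\mbox{otherwise}.
\]
Since $d_i=2$ for $i\in J$, we have
\begin{equation}
\sum_{i\ne j}d_i\xi_i=0,\qquad \sum_{i\ne j}d_i\,du_i\otimes d\xi_i=0,\qquad
\sum_{i\ne j}d_i\,d\xi_i\otimes d\xi_i=\sum_\alpha d\phi_\alpha\otimes d\phi_\alpha.
\label{cancel}
\end{equation}
Define
\[
\tilde G=g_X+\sum_{i\ne j}e^{2(u_i+\xi_i)}g_i.
\]

Both $G$ and $\tilde G$ are multiply warped products over $(X,g_X)$, so their Ricci tensors are block diagonal. By (\ref{ricbase}), (\ref{cancel}), (\ref{pullback}) and (\ref{excess}),
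\[
Ric_{\tilde G}|_X=Ric_G|_X-\sum_\alpha d\phi_\alpha\otimes d\phi_\alpha=-g_X+O(n^{-1/2}).
\]
For $i\ne j$, (\ref{ricfiber}) and the first identity in (\ref{cancel}) show that the eigenvalue of $Ric_{\tilde G}$ along $F_i$ is
\[
\kappa_i+c_ie^{-2u_i}\big(1-e^{-2\xi_i}\big)-\big(\xi_i''+H\xi_i'+e^{-2v}\Delta_{F_j}\xi_i\big).
\]
Here $\kappa_i=-1+O(n^{-1/2})$ by (\ref{excess}). The other terms are $O(\nu^{-1/2})=O(n^{-1/2})$ by (\ref{phibound}), (\ref{drift}) and $u_i\ge 0$. $\clubsuit$

\section{A Cylinder with Two Concave Boundaries}

\begin{prop}
There is an absolute constant $C_1$ with the following property. Let $n\ge n_0$, let $(N,h_N)$ be as in (\ref{N}), and let $A\ge\sqrt n$. Then $[-1,1]\times N$ has a metric $g$ with $\E(g)\le C_1\sqrt n$, such that near each boundary component
\[
g=dt^2+A^2e^{2t}\,\frac{h_N}{n-1},
\]
where $t\ge 0$ is the distance to that component.
\label{cylinder}
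\end{prop}
{\bf Proof of Proposition~\ref{cylinder}.} We construct a metric $\tilde G$ with $Ric_{\tilde G}+\tilde G=O(n^{-1/2})$ which equals
\[
d\tau^2+A^2e^{2\tau/\sqrt{n-1}}h_N
\]
near each boundary component, $\tau$ being the distance to it. Then $g=\tilde G/(n-1)$ has the required properties.

We first define a metric $G$ of the form (\ref{background}) over consecutive intervals $I_p,I_{p-1},\cdots,I_0$, listed in the order of increasing $r$. At the left end of $I_p$ we set $u_i=\log A$ for all $i$. Put $m_j=d_0+\cdots+d_j$. Near the left end of $I_j$ we shall have
\begin{equation}
u_0=\cdots=u_j\ge\log A,\qquad u_0'=\frac1{\sqrt{m_j}},\qquad u_i=0\quad\mbox{for}~~i>j.
\label{state}
\end{equation}
Since $m_p=n-1$, this gives the required form at the left end of $I_p$. On each $I_j$ we verify the hypotheses of Lemma~\ref{correct}, with $v=u_j$.
\vskip 5pt

{\bf Case 1.} Let $j\ge 1$, and put $m=m_{j-1}\ge 1$. On $I_j$ we take $u_i=u$ for $i<j$ and $u_i=0$ for $i>j$. In particular $\kappa_i=-1$ for $i>j$. The interval $I_j$ has two parts, and on each part we translate $r$ for convenience.

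On the first part we stop the growth of $F_j$. For $-n\le r\le T$, set
\[
a=\chi\Big(\frac rT\Big),\qquad \theta=1-a^2,\qquad
u'=\frac1{\sqrt{m+2\theta}},\qquad v'=\frac{\theta}{\sqrt{m+2\theta}},\qquad b=\frac{2\theta a^2}{m+2\theta}.
\]
This agrees with (\ref{state}) for $r\le 0$. We have $H=mu'+2v'=\sqrt{m+2\theta}$, and therefore
\[
Hu'=1,\qquad Hv'=1-a^2,\qquad m(u')^2+2(v')^2=1-b.
\]
Moreover,
\[
0\le v'\le 1,\qquad a^2(v')^2\le b\le 1,\qquad H^2\le n,\qquad H^2b\le 2.
\]
Take $T$ so large that $a',a'',b',u'',v''$ and $H'$ are at most $\frac1n$ in absolute value. The functions $u$ and $v$ are nondecreasing, so $e^{-2u}$ and $e^{-2v}$ are at most $A^{-2}\le\frac1n$. Now (\ref{eigen}) gives
\begin{equation}
\begin{array}{l}
\kappa_r=-1+b+O(n^{-1/2}),\qquad \kappa_j=-1+a^2+O(n^{-1/2}),\\[3pt]
\kappa_i=-1+O(n^{-1/2})\quad\mbox{for}~~i\ne j,
\end{array}
\label{target}
\end{equation}
which is (\ref{excess}). Near $r=T$ we have $a=1$, $b=0$ and $u'=1/\sqrt m$, and $v$ is constant. Write this constant as $\log\cosh s_0$, where $s_0>0$ and $\cosh^2s_0\ge n$.

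On the second part we shrink $F_j$ until it has curvature $-1$. For $0\le r\le T_1+n$, set
\[
s=s_0\Big(1-\chi\Big(\frac r{T_1}\Big)\Big),\qquad v=\log\cosh s,\qquad a=\frac{\tanh s}{\tanh s_0},\qquad b=0,\qquad u'=\frac1{\sqrt m}.
\]
These functions continue the previous ones smoothly. Take $T_1$, depending on $s_0$ and $n$, so large that $a',a'',v'$ and $v''$ are at most $\frac1n$ in absolute value. Since $v'\le 0$, the function $H=\sqrt m+2v'$ satisfies $H^2\le n$. Also
\[
0\le a^2+e^{-2v}-1=\frac{\tanh^2s}{\sinh^2s_0}\le\frac1{\cosh^2s_0}\le\frac1n.
\]
By (\ref{eigen}),
\[
\begin{array}{l}
\kappa_r=-1-2v''-2(v')^2,\qquad \kappa_j=-e^{-2v}-v''-Hv',\\[3pt]
\kappa_i=-1-c_ie^{-2u}-2v'/\sqrt m\quad\mbox{for}~~i<j.
\end{array}
\]
As $|Hv'|\le n^{-1/2}$, we obtain (\ref{target}) again. For $r\ge T_1$ we have $v=a=b=0$, and (\ref{state}) holds with $j-1$ in place of $j$. Thus (\ref{slow}), (\ref{Hbound}) and (\ref{excess}) hold on all of $I_j$.
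\vskip 5pt

{\bf Case 2.} Let $j=0$. Here we reverse the growth of the last factor $F_0$. Take $u_i=0$ for $i\ge 1$. For $-n\le r\le T+n$, set
\[
\vartheta=\pi\chi\Big(\frac rT\Big),\qquad v'=\frac{\cos\vartheta}{\sqrt{d_0}},\qquad a=\sin\vartheta,\qquad b=a^2.
\]
This agrees with (\ref{state}) for $r\le 0$. The function $v$ is symmetric about $r=T/2$ and is never smaller than its initial value. We have $H=\sqrt{d_0}\cos\vartheta$, and
\[
\kappa_r=-1+b-H',\qquad \kappa_0=-1+a^2-v'',\qquad \kappa_i=-1\quad\mbox{for}~~i\ge 1.
\]
So (\ref{slow}), (\ref{Hbound}) and (\ref{excess}) hold when $T$ is large.
\vskip 5pt

We now apply Lemma~\ref{correct} on each $I_j\times N$. The corrections vanish near the ends of the intervals, so the corrected metrics fit together smoothly and their errors do not add up. Near the right end of $I_0$, the metric is the mirror image of the metric near the left end of $I_0$. We can therefore continue it by the mirror image of the corrected metric on $(I_p\cup\cdots\cup I_1)\times N$. This gives $\tilde G$. $\clubsuit$

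\section{Proof of Theorem~\ref{defect}}

The main step is the construction of caps.

\begin{prop}
There is an absolute constant $C_0$ such that, for every $n\ge 1$ and every sufficiently large $\rho$, there is an $n$-cap of radius $\rho$ with $\E<C_0\sqrt n$.
\label{caps}
\end{prop}
{\bf Proof of Proposition~\ref{caps}.} First let $n<n_0$. Fix a metric $g_*$ on $B^n$ which is the product $dr^2+g_{S^{n-1}}$ near the boundary. On $[0,1]\times S^{n-1}$ take the metric
\[
dr^2+\rho^2e^{2r(1-\chi(r))}g_{S^{n-1}},
\]
and attach $(B^n,\rho^2g_*)$ along $r=1$. This is an $n$-cap of radius $\rho$, and its curvature is bounded independently of $\rho\ge 1$. Only finitely many dimensions occur here. So we can fix $C_0>\max\{1,C_1\}$ which exceeds $\E$ for all these caps.

Now let $n\ge n_0$, and assume that the proposition holds in all lower dimensions. Put $\Theta=C_0\sqrt n$.

The cylinder $[-1,1]\times N$ embeds in $\R^n$. To see this, note first that $F_0\times\R$ embeds in $\R^{d_0+1}$. If $Y^k\times\R$ embeds in $\R^{k+1}$, then $Y\times\R^3$ embeds in $\R^{k+3}$. So does $Y\times\Sigma\times\R$, because $\Sigma\times\R$ embeds in $\R^3$. We repeat this step $p$ times.

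Place the cylinder in the interior of $B^n$, and put
\[
W=B^n\setminus\big((-1,1)\times N\big),\qquad \partial_+W=\{-1,1\}\times N.
\]
Let $W_0=[0,1]\times S^{n-1}$ be a small collar of $\partial B^n$, with $\partial_+W_0=\{1\}\times S^{n-1}$. Give it the metric $dr^2+\rho^2e^{2r}g_{S^{n-1}}$. On $\{r\ge 0\}$ the same formula defines an asymptotically hyperbolic metric with $\E=(n-2)\rho^{-2}$. Hence the metric on $W_0$ is $\Theta$-extendable when $\rho\ge\sqrt n$.

Every component of $W$ meets $\partial_+W$. Therefore $W$ has a handle decomposition relative to $W_0$ with no handle of index $n$ (apply \cite[Theorem 8.1]{Mi} to the reversed cobordism). That is, $W$ is obtained from $W_0$ by finitely many elementary enlargements of index at most $n-1$. By the induction hypothesis and Lemma~\ref{handle}, the metric on $W_0$ extends to a $\Theta$-extendable metric on $W$.

By Lemma~\ref{funnel}, we may assume that its extension to $\hat W$ equals
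\[
x^{-2}\Big(dx^2+\frac{h_N}{n-1}\Big)
\]
for small $x$, near both components of $\partial_+\hat W$. Take $A\ge\sqrt n$ large and put $x=e^{-t}/A$. Near $t=0$ the metric is $dt^2+A^2e^{2t}h_N/(n-1)$. Remove $\{x<1/A\}$, and glue in the cylinder of Proposition~\ref{cylinder} by the identity map of $N$ at both ends.

The resulting manifold is diffeomorphic to $B^n$ relative to $W_0$. Its metric is smooth, and it has $\E<\Theta$ because $C_1<C_0$. This is the required cap. $\clubsuit$
\vskip 5pt

We can now prove Theorem~\ref{defect}. We may assume that $M$ is connected. Choose a proper Morse function on $M$ which is bounded below and has distinct critical values. Its regular sublevel sets give a sequence of elementary enlargements
\[
\emptyset=W_0\subset W_1\subset W_2\subset\cdots,\qquad \partial_+W_i=\partial W_i,\qquad \bigcup_iW_i=M.
\]
If $M$ is compact, the sequence ends with $M$.

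Let $\Theta=C_0\sqrt n$. By Proposition~\ref{caps}, Lemma~\ref{handle} applies to handles of every index $k\le n$. We obtain $\Theta$-extendable metrics on all the $W_i$, each extending the one before. They define a smooth metric $g$ on $M$ with $\E(g)\le\Theta$.

If $M$ is not compact, a curve which leaves every compact set runs from $W_i$ to $\partial W_{i+1}$ for all large $i$. Each such passage has length at least $1$, so $g$ is complete. $\clubsuit$

\section{Proofs of Theorems~\ref{main} and~\ref{boundary}}

{\bf Proof of Theorem~\ref{main}.} Suppose first that $C_0\sqrt n\le (n-1)/2$. The metric of Theorem~\ref{defect} then has negative Ricci curvature. After scaling, it satisfies (\ref{pinch}) with
\[
\Lambda=\frac{n-1+C_0\sqrt n}{n-1-C_0\sqrt n}\le 1+\frac{4C_0\sqrt n}{n-1}\le 1+\frac{6C_0}{\sqrt n}.
\]
Only finitely many dimensions $n\ge 3$ remain. They are covered by Lohkamp's theorem (\ref{lohkamp}) if $C\ge 6C_0$ is taken large enough. $\clubsuit$
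\vskip 5pt

\noindent{\bf Proof of Theorem~\ref{boundary}.} Let $\Theta=C_0\sqrt n$.

(i) By Theorem~\ref{defect}, $Z=\partial M$ has a metric $g_Z$ with $\E(g_Z)\le C_0\sqrt{n-1}<\Theta$. The metric
\[
dr^2+\cosh^2r\,g_Z\quad\mbox{on}~~[0,\infty)\times Z
\]
is one half of the metric (\ref{extension}) with $k=n-1$. Its boundary $\{r=0\}$ is totally geodesic. By (\ref{extdefect}), its restriction to a collar $W_0=[0,1]\times Z$ of $\partial M$ is $\Theta$-extendable, where $\partial_+W_0=\{1\}\times Z$.

The manifold $M$, with $\partial_+M=\emptyset$, is obtained from $W_0$ by finitely many elementary enlargements. By Lemma~\ref{handle} and Proposition~\ref{caps}, the metric extends to $M$ with $\E<\Theta$.

(ii) The manifold $M$, with $\partial_+M=\partial M$, is obtained from the empty set by finitely many elementary enlargements. So it has a $\Theta$-extendable metric. Identifying $\hat M$ with $M$ along a collar, we get an asymptotically hyperbolic metric on $M$ with $\E<\Theta$. Lemma~\ref{funnel} changes its conformal infinity to $[h]$ and keeps this bound. $\clubsuit$

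\begin{thebibliography}{99}
\bibitem{An} M.T. Anderson, Dehn filling and Einstein metrics in higher dimensions, J. Differential Geom. 73 (2006), 219-261.
\bibitem{AW} T. Andrade and B. Withers, A simple holographic model of momentum relaxation, J. High Energy Phys. 05 (2014), 101.
\bibitem{Be} A.L. Besse, Einstein manifolds, Ergeb. Math. Grenzgeb. (3) 10, Springer, Berlin, 1987.
\bibitem{DG} A. Donos and J.P. Gauntlett, Holographic Q-lattices, J. High Energy Phys. 04 (2014), 040.
\bibitem{FJ} F.T. Farrell and L.E. Jones, Negatively curved manifolds with exotic smooth structures, J. Amer. Math. Soc. 2 (1989), 899-908.
\bibitem{GY} L.Z. Gao and S.T. Yau, The existence of negatively Ricci curved metrics on three-manifolds, Invent. Math. 85 (1986), 637-652.
\bibitem{GL} C.R. Graham and J.M. Lee, Einstein metrics with prescribed conformal infinity on the ball, Adv. Math. 87 (1991), 186-225.
\bibitem{GT} M. Gromov and W. Thurston, Pinching constants for hyperbolic manifolds, Invent. Math. 89 (1987), 1-12.
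\bibitem{GSW} M. Gursky, J. Streets and M. Warren, Existence of complete conformal metrics of negative Ricci curvature on manifolds with boundary, Calc. Var. PDEs 41 (2011), 21-43.
\bibitem{GV} M. Gursky and J. Viaclovsky, Fully nonlinear equations on Riemannian manifolds with negative curvature, Indiana Univ. Math. J. 52 (2003), 399-420.
\bibitem{LZ} A. Li and H. Zhu, Some fully nonlinear problems on manifolds with boundary of negative admissible curvature, arXiv preprint, February 2011.
\bibitem{Loh} J. Lohkamp, Metrics of negative Ricci curvature, Ann. of Math. (2) 140 (1994), 655-683.
\bibitem{MP} R. Mazzeo and F. Pacard, Maskit combinations of Poincar\'e-Einstein metrics, Adv. Math. 204 (2006), 379-412.
\bibitem{Mi} J. Milnor, Lectures on the $h$-cobordism theorem, Princeton University Press, Princeton, NJ, 1965.
\bibitem{Na1} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. (2) 60 (1954), 383-396.
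\bibitem{Na2} J. Nash, The imbedding problem for Riemannian manifolds, Ann. of Math. (2) 63 (1956), 20-63.
\bibitem{On} P. Ontaneda, Riemannian hyperbolization, Publ. Math. Inst. Hautes \'Etudes Sci. 131 (2020), 1-72.
\end{thebibliography}
\end{document}
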